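\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Td}{{\mathbb T^d}}
\newcommand{\pat}{\partial_t}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathsf d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title[Weak solutions in incompressible elastodynamics]{Global existence and non-uniqueness\\ in incompressible elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

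\begin{document}

\begin{abstract}
We construct weak solutions of incompressible nonlinear elastodynamics in dimension $d\ge2$, for a general stored energy that need not be convex. Every datum of finite energy has global solutions whose energy exceeds the initial one by an arbitrarily small amount. For a dense set of data, and for strong planar vortex sheets in an undeformed body, infinitely many solutions conserve the energy exactly. The solutions are families of volume-preserving homeomorphisms, so the kinematic constraints of elasticity hold. The results include ideal magnetohydrodynamics with a frozen-in field, also in two dimensions.
\end{abstract}

\maketitle

\section{Introduction}
We consider an incompressible elastic body on the torus $\Td$, $d\ge2$. In Eulerian variables its equations are
\begin{equation}\label{eq:el}
\begin{aligned}
\pat u+\divv\big(u\otimes u-\Sigma(F)\big)+\nabla\pi&=0,\\
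\pat F_j+\divv(F_j\otimes u-u\otimes F_j)&=0,\\
\divv u=\divv F_j&=0 .
\end{aligned}
\end{equation}
Here $u$ is the velocity, $\pi$ is the pressure, and $F$ is a $d\times m$ matrix field with columns $F_1,\dots,F_m$. The Cauchy stress $\Sigma(F)=DW(F)F^T$ comes from a stored energy $W\in C^1(\RR^{d\times m};[0,\infty))$. Throughout we assume only that
\begin{equation}\label{eq:W}
W(QF)=W(F)\quad\text{for }Q\in SO(d),\qquad |F|^2+|\Sigma(F)|\le C_W\big(1+W(F)\big).
\end{equation}
The first condition is frame indifference, and it makes $\Sigma$ symmetric. Classical solutions conserve the energy
\[
\cE(t)=\int_\Td \tfrac12|u|^2+W(F).
\]
We call a weak solution \emph{admissible} if $\cE(t)\le\cE(0)$ for all $t$. A \emph{datum of finite energy} is a pair $(u_0,F_0)$ of fields such that $u_0$ and the columns of $F_0$ are solenoidal, $u_0\in L^2$ and $W(F_0)\in L^1$.

We prove one existence and two non-uniqueness results:
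\begin{enumerate}[(A)]
\item Every datum of finite energy has global weak solutions, with an arbitrarily small excess of energy.
\item A dense set of data has infinitely many global weak solutions of constant energy.
\item Locally in time, the same holds for strong planar vortex sheets in a homogeneously deformed body.
\end{enumerate}
The statements are given in Section~\ref{ssec:res}.

\subsection{Background of the model}
In elasticity $m=d$ and $F$ is the deformation gradient. Condition \eqref{eq:W} holds for the neo-Hookean energy $W=\frac12|F|^2$, for Mooney--Rivlin energies, and for many energies with several wells. The bound on $\Sigma$ is a condition used by Ball \cite{Ball}. For $m=1$ and $W=\frac12|F|^2$, system \eqref{eq:el} is ideal magnetohydrodynamics (MHD), with magnetic field $F$.

In both cases $F$ is not an independent unknown. If $X$ is the flow of $u$, then $F\circ X=\nabla X\,F_0$. This kinematic relation has to survive in any weak solution that is meant to describe a body.

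\subsection{What is known}
Global existence and uniqueness in nonlinear elastodynamics is Problem~12 on Ball's list \cite{Ball}. For incompressible bodies, global classical solutions are known near equilibrium, by Ebin \cite{Ebin} and Sideris--Thomases \cite{ST} for $d=3$, and by Lei \cite{Lei} for $d=2$. For MHD near a strong uniform field see \cite{BSS}.

For large data the energy bound does not allow one to pass to the limit in $u\otimes u$ or in $\Sigma(F)$. Compensated compactness gives weak solutions in one space dimension \cite{DiP}. In several dimensions, compressible polyconvex elasticity has measure-valued solutions \cite{DST}. We know of no earlier theorem that gives global weak solutions of incompressible elastodynamics for arbitrary large data, even smooth neo-Hookean ones.

Convex integration has settled the case $F=0$, the Euler equations. Every $L^2$ datum has a weak solution \cite{Wie}, and by a recent result even an admissible one \cite{Adm}. Admissible solutions are not unique for a dense set of data \cite{DLS,SW}, nor for the flat vortex sheet \cite{Sz}.

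For three-dimensional ideal MHD, non-conservative solutions were built in \cite{BLN,BBV,FLS,EPP}. The plane wave constructions for MHD use oscillations whose wave vector is orthogonal to both the velocity and the field perturbation. In the plane the corresponding relaxation degenerates \cite{FLS}, and in elasticity there are $d$ frozen-in fields instead of one. Non-uniqueness for a nonlinear Lam\'e system, which is a different, compressible model, was shown in \cite{MQ}.

\subsection{Results}\label{ssec:res}
Fix a datum $(u_0,F_0)$ of finite energy $E_0$.

\begin{defi}\label{def:sol}
A \emph{configuration} is a measure-preserving homeomorphism $X$ of $\Td$, with $X-\id$ periodic, such that $\nabla X\in L^q$ for all $q<\infty$, $\det\nabla X=1$ a.e., and $W(\nabla XF_0)\in L^1$. The distance between two configurations is
\[
\begin{aligned}
\dd(X,X')={}&|X-X'|_\infty+|X^{-1}-X'^{-1}|_\infty+\sum_{q\ge1}2^{-q}\min\{1,|\nabla X-\nabla X'|_q\}\\
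&+|W(\nabla XF_0)-W(\nabla X'F_0)|_1 .
\end{aligned}
\]
A \emph{motion} on an interval $I$ is a $\dd$-continuous curve of configurations with $X-\id\in C^1(I;L^2)$. Its Eulerian fields are
\begin{equation}\label{eq:uF}
u=\pat X\circ X^{-1},\qquad F=(\nabla XF_0)\circ X^{-1}.
\end{equation}
A motion is a \emph{weak solution} if $(u,F)$ solves \eqref{eq:el} in distributions, the first equation being tested with solenoidal fields.
\end{defi}

For every motion, $u,F\in C(I;L^2)$ and $\cE$ is continuous (Lemma~\ref{lem:conf}). Initial data are therefore attained strongly. The body has no cracks or cavities and does not interpenetrate. The weak momentum equation says that the action is stationary when $X$ is composed with smooth volume-preserving diffeomorphisms.

\subsubsection{Existence for every datum}
The energy of the solution can be prescribed, as long as it lies slightly above $E_0$.

\begin{thm}\label{thm:A}
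For every $\epsilon>0$ there is a continuous $\beta:[0,\infty)\to[0,\epsilon]$ with $\beta(0)=0$ and the following property. Let $e\in C([0,\infty))$ satisfy $e(0)=E_0$ and $e(t)>E_0+\beta(t)$ for $t>0$. Then there is a weak solution on $[0,\infty)$ with
\[
X(0)=\id,\qquad u(0)=u_0,\qquad \cE(t)=e(t)\quad\text{for all }t\ge0 .
\]
In particular, $(u_0,F_0)$ has a continuum of global weak solutions with $\cE\le E_0+2\epsilon$.
\end{thm}

\subsubsection{Non-uniqueness of admissible solutions}
After an arbitrarily small change of the datum no excess is needed.

\begin{thm}\label{thm:B}
For every $\epsilon>0$ there are a configuration $X_*$ and a solenoidal field $u_*\in L^2$ with
\[
\dd(X_*,\id)+|u_*-u_0|_2<\epsilon
\]
such that the conditions $X(0)=X_*$, $u(0)=u_*$ are met by infinitely many weak solutions on $[0,\infty)$ with constant energy. They are also met by a continuum of weak solutions with strictly decreasing energy.
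\end{thm}

\subsubsection{Riemann data}
The data of Theorem~\ref{thm:B} come out of an iteration. The next ones are explicit. For $F_0=\Id$ they describe two undeformed slabs sliding past each other.

\begin{thm}\label{thm:C}
Let $F_0$ be a constant matrix and $u_0=U\sgn(\sin2\pi x_2)\,\mathbf e_1$. If $U\ge U_0(W,F_0)$, then on some interval $[0,t_*)$ there are infinitely many weak solutions with $X(0)=\id$, $u(0)=u_0$ and constant energy. There is also a continuum of them with strictly decreasing energy.
\end{thm}

\subsection{Scope of the results}
For $W=\frac12|F|^2$, the relative energy method \cite{Daf} shows that an admissible solution agrees with the classical one as long as the latter exists. So for smooth data the multiplicity in Theorem~\ref{thm:A} is impossible without an excess of energy. Theorems~\ref{thm:B} and~\ref{thm:C} show that for rough data admissibility does not give uniqueness, even when $W$ is uniformly convex.

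We do not prove that \emph{every} datum has an exactly admissible solution. We also do not treat boundaries or compressible bodies. The pressure is only a distribution, and we make no claim about the form of the equations that involves the product $\pi\operatorname{cof}\nabla X$.

\subsection{The case of ideal MHD}
All three theorems apply to ideal MHD in every dimension $d\ge2$. In each solution, $F(t)$ is an $L^2$ limit of push-forwards of $F_0$ by smooth volume-preserving diffeomorphisms isotopic to the identity. This is visible from the construction. Hence, for fields of mean zero, the magnetic helicity is conserved when $d=3$, and the distribution function of the magnetic potential is conserved when $d=2$. This includes the solutions that dissipate energy.

\subsection{Method}
The starting point is the work of Burczak, Modena and Sz\'ekelyhidi on power-law fluids \cite{BMS}. Their building blocks are concentrated and they travel. Concentration makes the constitutive stress of a block, and its contribution to the energy, negligible next to its Reynolds stress. The constitutive law can then be treated as an error, and the \emph{total} energy can be prescribed. Concentrated blocks go back to \cite{BV,MS}, and travelling ones to \cite{BV,BCV}.

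We carry this idea from a viscous stress to an elastic one. The new difficulty is that an elastic stress remembers the whole history of the flow. A stationary block, however thin, shears the material more and more. Here travelling plays a new role. Our block is a thin shear pulse that crosses the body at high speed and returns each material layer to where it found it. Inside the pulse the strain is of a large fixed size $\Gamma$, and outside it is zero. The pulse solves the Euler equations up to a stress of size $1/\Gamma$. Its elastic energy tends to zero with its width, while its kinetic energy stays fixed. Unlike in \cite{BMS}, concentration in one direction is enough.

We add a pulse by composing the motion with a volume-preserving diffeomorphism, so the equation for $F$ is never relaxed. Diffeomorphisms were used to keep a magnetic field frozen in by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. The pulses are added one at a time, as in the steps of Nash \cite{Nash}.

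To start the iteration we need a global motion that solves the momentum equation up to a small stress. It cannot be obtained by mollifying a measure-valued solution, since mollification destroys \eqref{eq:uF}. Instead we damp the velocity by the gradient flow of $\sigma|Du|_{L^\infty}$. The damping stress has mass at most $\sigma$, and the dissipation bounds the Lipschitz constant of the motion.

\subsection{Plan of the proofs}
Section~\ref{sec:main} states the main proposition, and Section~\ref{sec:pre} collects tools. The pulses are built in Section~\ref{sec:waves}, added to a motion in Section~\ref{sec:def}, and estimated in Section~\ref{sec:est}. The main proposition is proved in Section~\ref{sec:pfmain} and iterated in Section~\ref{sec:iter}. Sections~\ref{sec:A}--\ref{sec:C} prove the theorems. Three technical lemmas are proved in the appendix.

\subsection{Notation}
We write $\Td=\RR^d/\ZZ^d$, and $|\cdot|_q$ for the norm of $L^q(\Td)$. Matrices carry the Frobenius norm, and $\divv$ acts on their rows. We put $Dv=\frac12(\nabla v+\nabla v^T)$. The space of solenoidal $L^2$ fields is $H$, with scalar product $\langle\cdot,\cdot\rangle$ and orthogonal projection $\mathbb P$. Set
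\[
\Psi(v)=|Dv|_\infty,\qquad
|g|_*=\sup\big\{\langle g,\varphi\rangle:\ \varphi\in C^\infty,\ \divv\varphi=0,\ \Psi(\varphi)\le1\big\}.
\]
The seminorm $|\cdot|_*$ vanishes on gradients, and $|\divv A|_*\le|A|_1$ for symmetric $A$. Since $|\nabla\varphi|_2^2=2|D\varphi|_2^2$ for solenoidal $\varphi$, we have $|g|_*\le C|g|_2$ when $g$ has mean zero. Objects that belong to a motion $\tilde X$ carry a tilde, and likewise for other decorations.

\section{Main proposition: one stage of the iteration}\label{sec:main}
For a motion $X$ write
\[
T=u\otimes u-\Sigma(F),\qquad N=\pat u+\divv T .
\]
Put $M=4d$.

\begin{defi}\label{def:sub}
A motion on an open interval $I$ is \emph{regular} if $u$ is smooth on $I\times\Td$, $\int u$ is constant in time, and every $X(t)$ is bi-Lipschitz. Its \emph{residual} is $r(t)=|N(t)|_*$. Given $e\in C(I)$, its \emph{energy gap} is $\gamma=e-\cE$. A regular motion is a \emph{subsolution for $e$} if
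\[
Mr(t)<\gamma(t)\qquad\text{for all }t\in I .
\]
\end{defi}

\begin{remark}\label{rem:kin}
A regular motion satisfies the last two lines of \eqref{eq:el}. Indeed, $\divv u=0$ because $X$ preserves measure. For smooth $\varphi$ we have $\int F_j\cdot\varphi=\int(\nabla XF_{0,j})\cdot\varphi(X)$. The choice $\varphi=\nabla\phi$ gives $\divv F_j=0$. Differentiating in time and using $\pat\nabla X=\nabla u(X)\nabla X$ gives the equation for $F_j$.
\end{remark}

One stage halves the gap wherever a given cutoff equals one.

\begin{prop}\label{prop:main}
There is a constant $M_1=M_1(d)$ with the following property. Let $X$ be a subsolution for $e$ on $I$, let $\chi\in C^\infty(I;[0,1])$, and let $\eta\in C(I;(0,\infty))$. Then there is a subsolution $\tilde X$ for $e$ which equals $X$ outside $\supp\chi$ and satisfies, at every time,
\begin{subequations}\label{eq:main}
\begin{align}
|\tilde u-u|_2&\le M_1\gamma^{1/2},\label{eq:main-u}\\
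\dd(\tilde X,X)&\le\eta,\label{eq:main-X}\\
\big|\tilde\gamma-(1-\tfrac12\chi^2)\gamma\big|&\le\eta.\label{eq:main-g}
\end{align}
\end{subequations}
\end{prop}

\section{Preliminaries}\label{sec:pre}

\subsection{Control of the elastic terms}
The next lemma is the reason why a large strain on a small set is harmless.

\begin{lem}\label{lem:conf}
\begin{enumerate}[(a)]
\item The space of configurations is complete. The fields $F\in L^2$, $W(F)\in L^1$ and $\Sigma(F)\in L^1$ defined by \eqref{eq:uF} depend continuously on $X$. The maps $(X,f)\mapsto f\circ X^{\pm1}$ are continuous with values in $L^q$, for $f\in L^q$ and $1\le q<\infty$.
\item Let $X,X'$ be measure-preserving $\Lambda$-bi-Lipschitz homeomorphisms with Jacobian one and with $X-\id$, $X'-\id$ periodic. Then they are configurations, and
\[
W(\nabla XF_0)\le C_\Lambda\big(1+W(F_0)\big)\qquad\text{a.e.}
\]
For each $\eta>0$ there is $\delta=\delta(\eta,\Lambda,W,F_0)>0$ such that $|X-X'|_\infty+|\nabla X-\nabla X'|_1\le\delta$ implies $\dd(X,X')\le\eta$.
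\end{enumerate}
\end{lem}

\subsection{The residual as a stress}
\begin{lem}\label{lem:stress}
Let $X$ be a regular motion on $I$ and $\eta\in C(I;(0,\infty))$. Then $r$ is continuous, and there is a smooth symmetric traceless field $R$ on $I\times\Td$ such that, at every time,
\[
|R|_1\le r+\eta,\qquad |N+\divv R|_*\le\eta .
\]
\end{lem}

Lemmas~\ref{lem:conf} and~\ref{lem:stress} are proved in the appendix.

\subsection{Decomposition into rank-one tensors}
The following is a special case of \cite[Lemma 2.4]{DS}, with the directions normalised.

\begin{lem}\label{lem:nash}
There are a finite set $K$ of unit vectors, each parallel to a vector of $\ZZ^d$, and smooth functions $c_k$, such that $A=\sum_{k\in K}c_k(A)^2\,k\otimes k$ for every symmetric $A$ with $|A-\Id|\le\frac12$.
\end{lem}

\subsection{Two-scale families}\label{ssec:two}
Let $n$ be a unit vector parallel to a vector of $\ZZ^d$, and let $\omega>0$. The frequency $\lambda$ ranges over the positive numbers with $\lambda n\in\ZZ^d$. Put
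\[
\vartheta=\lambda(n\cdot x-\omega t),\qquad \varepsilon=1/\lambda .
\]
A \emph{two-scale family} is a family of functions $f(t,x)=\mathsf f(t,x,\vartheta,\varepsilon)$, where $\mathsf f$ is smooth on $I\times\Td\times\TT\times[0,1]$. Its \emph{principal part} is $f^0=\mathsf f|_{\varepsilon=0}$.

Sums and products of two-scale families are two-scale families. So is $(\pat+\omega n\cdot\nabla)f$, because this operator annihilates $\vartheta$. In the principal part it acts on the slow variables $(t,x)$ only.

For continuous $\phi$, as $\lambda\to\infty$,
\begin{equation}\label{eq:avg}
\int_\Td f\phi\to\int_\Td\int_0^1f^0\phi\,d\vartheta\,dx,\qquad
\int_\Td|f|\to\int_\Td\int_0^1|f^0|\,d\vartheta\,dx,
\end{equation}
locally uniformly in $t$. To see this, approximate the continuous integrands uniformly by trigonometric polynomials in $(x,\vartheta)$.

\begin{lem}\label{lem:weak}
Let $g$ be a two-scale family of vector fields with $\int_\Td g\,dx=0$ and $\int_0^1g^0\,d\vartheta=0$. Then $|g|_*\to0$ as $\lambda\to\infty$, locally uniformly in $t$.
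\end{lem}

\begin{proof}
It suffices to test with solenoidal $\varphi$ of mean zero and $\Psi(\varphi)\le1$. These form a precompact subset of $L^2$. Since $g$ is bounded, the claim follows from \eqref{eq:avg}.
\end{proof}

\section{Travelling shear waves}\label{sec:waves}
Let $k\in K$. Choose a unit vector $n\perp k$ parallel to a vector of $\ZZ^d$.

\subsection{The concentrated profile}
Fix $h\in C_c^\infty((0,1))$ with $\int(h'')^2=1$. The wave has a \emph{strain} $\Gamma\ge1$ and a \emph{width} $\mu\in(0,\Gamma^{-2})$. Its profile $\Xi$ is $1$-periodic, and its profile and speed are given by
\[
\Xi(\vartheta)=\Gamma\mu^2h(\vartheta/\mu)\quad\text{on }[0,1),\qquad \omega=\Gamma^{-1}\mu^{-1/2}\ge1 .
\]
Then $\int_0^1\Xi''=0$ and
\begin{equation}\label{eq:prof}
|\Xi''|\le C\Gamma,\qquad \omega^2\!\int_0^1(\Xi'')^2=1,\qquad
\omega\!\int_0^1|\Xi''|\le\mu^{1/2},\qquad \omega^2\!\int_0^1|\Xi''|\le\Gamma^{-1}.
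\end{equation}
These four relations will control, in order, the strain, the kinetic energy, the interaction with the background flow, and the time derivative of the wave.

\subsection{The wave as a diffeomorphism}
Let $a\in C_c^\infty(I\times\Td)$, and let $J\subset I$ be the projection of $\supp a$. Define
\[
\xi=\varepsilon^2\divv\big(a\,\Xi(\vartheta)(k\otimes n-n\otimes k)\big)=\varepsilon\,\zeta(t,x,\vartheta,\varepsilon),
\]
where
\[
\zeta=a\,\Xi'(\vartheta)k+\varepsilon\,\Xi(\vartheta)\big((n\cdot\nabla a)k-(k\cdot\nabla a)n\big).
\]
The field $\xi$ is solenoidal and has mean zero. For each fixed $t$ let $Y(t)$ be the time-one map of the autonomous field $\xi(t,\cdot)$.

\begin{lem}\label{lem:Y}
The maps $Y(t)$ are volume-preserving diffeomorphisms, smooth in $(t,x)$, with the following properties.
\begin{enumerate}[(i)]
\item $Y(t)=\id$ for $t\notin J$. For every $t$, $Y(t)=\id$ outside a closed set of measure $\mu$. Moreover $\int(Y-\id)=0$.
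\item $\lambda(Y^{\pm1}-\id)$, $\nabla(Y^{\pm1})$ and $\pat Y$ are two-scale families. Their principal parts are
\[
\pm a\,\Xi'k,\qquad \Id\pm a\,\Xi''\,k\otimes n,\qquad -\omega a\,\Xi''k .
\]
\item If $f$ is a two-scale family, then so is $f\circ Y^{-1}$, and it has the same principal part.
\end{enumerate}
\end{lem}

\begin{proof}
The field $\xi$ vanishes outside the slabs $\{\vartheta\in[0,\mu]+\ZZ\}$, which have measure $\mu$. Its flow preserves measure, so $\int(Y-\id)=\int\xi=0$. This gives (i).

Let $Z_s(t,x,\vartheta,\varepsilon)$ solve
\[
\partial_sZ=\zeta(t,\,x+\varepsilon Z,\,\vartheta+n\cdot Z,\,\varepsilon),\qquad Z_0=0 .
\]
It is smooth in all variables, including at $\varepsilon=0$, and periodic in $x$ and $\vartheta$. The flow of $\xi(t,\cdot)$ is $x\mapsto x+\varepsilon Z_s$, so $Y^{\pm1}=\id+\varepsilon Z_{\pm1}$. At $\varepsilon=0$ we have $Z_s=s\,a\,\Xi'(\vartheta)k$, because $n\cdot k=0$. Now (ii) follows from
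\[
\nabla(Y^{\pm1})=\Id+\varepsilon\nabla_xZ_{\pm1}+\partial_\vartheta Z_{\pm1}\otimes n,\qquad
\pat Y=\varepsilon\,\pat Z_1-\omega\,\partial_\vartheta Z_1 .
\]
Finally $f\circ Y^{-1}=\mathsf f(t,x+\varepsilon Z_{-1},\vartheta+n\cdot Z_{-1},\varepsilon)$, and $n\cdot Z_{-1}=0$ at $\varepsilon=0$. This gives (iii).
\end{proof}

\section{Definition of the new motion}\label{sec:def}
This section and the next show that one wave adds one rank-one stress, at the exact cost in kinetic energy.

\begin{prop}\label{prop:step}
Let $X$ be a regular motion on $I$, and let $k\in K$, $a\in C_c^\infty(I\times\Td)$ and $\eta>0$. There is a regular motion $\tilde X$ which equals $X$ for $t\notin J$ and satisfies, at every time,
\begin{subequations}
\begin{align}
\big|\tilde N-N-\divv(a^2k\otimes k)\big|_*&\le\eta,\label{eq:st-N}\\
\Big|\tilde\cE-\cE-\tfrac12\int a^2\Big|&\le\eta,\label{eq:st-E}\\
|\tilde u-u|_2^2&\le\int a^2+\eta,\label{eq:st-u}\\
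\dd(\tilde X,X)&\le\eta.\label{eq:st-X}
\end{align}
\end{subequations}
\end{prop}

\subsection{The velocity increment}
Set $\tilde X=Y\circ X$. Then
\[
\tilde u=(\pat Y+\nabla Y\,u)\circ Y^{-1}
\]
is smooth and solenoidal. Let $z=\tilde u-u$. By Lemma~\ref{lem:Y}(i),
\[
\int z=\frac d{dt}\int(\tilde X-X)=\frac d{dt}\int(Y-\id)=0 .
\]
Together with Lemma~\ref{lem:conf}(b), this shows that $\tilde X$ is a regular motion. By Lemma~\ref{lem:Y}(ii)--(iii), $z$ is a two-scale family with
\begin{equation}\label{eq:z0}
z^0=a\,(n\cdot u-\omega)\,\Xi''(\vartheta)\,k .
\end{equation}

\subsection{The error terms}
Since $\divv z=0$,
\[
\pat z=(\pat+\omega n\cdot\nabla)z-\omega\divv(z\otimes n+n\otimes z).
\]
Using also $k\cdot\nabla\vartheta=0$, we obtain
\begin{equation}\label{eq:split}
\tilde N-N-\divv(a^2k\otimes k)=g+\divv\big(R_{time}+R_{lin}+R_{quadr}+R_{el}\big),
\end{equation}
where
\[
\begin{aligned}
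g&=(\pat+\omega n\cdot\nabla)z+\big(\omega^2(\Xi'')^2-1\big)(k\cdot\nabla a^2)\,k,\\
R_{time}&=-\omega(z\otimes n+n\otimes z),\\
R_{lin}&=u\otimes z+z\otimes u,\\
R_{quadr}&=z\otimes z-\omega^2a^2(\Xi'')^2\,k\otimes k,\\
R_{el}&=\Sigma(F)-\Sigma(\tilde F).
\end{aligned}
\]
All four tensors are symmetric.

\section{Estimates}\label{sec:est}
We finish the proof of Proposition~\ref{prop:step}. All estimates are uniform in $t\in J$. Constants $C$ may depend on $X$ and $a$, but not on $\Gamma,\mu,\lambda$. We write $o(1)$ for a quantity that tends to zero as $\lambda\to\infty$ with $\Gamma$ and $\mu$ fixed.

\subsection{The inertial terms}
From \eqref{eq:avg}, \eqref{eq:prof} and \eqref{eq:z0},
\begin{equation}\label{eq:e1}
|z|_1+|R_{lin}|_1\le C\mu^{1/2}+o(1),\qquad |R_{time}|_1\le C\Gamma^{-1}+o(1).
\end{equation}
The principal part of $R_{quadr}$ is $a^2\big((n\cdot u)^2-2\omega\,n\cdot u\big)(\Xi'')^2k\otimes k$. Hence
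\begin{equation}\label{eq:e2}
|R_{quadr}|_1\le C\omega^{-1}+o(1)=C\Gamma\mu^{1/2}+o(1).
\end{equation}
The field $g$ has mean zero in $x$, because $\int z=0$ and its second term is a divergence. Its principal part has mean zero in $\vartheta$, by \eqref{eq:prof} and \eqref{eq:z0}. So Lemma~\ref{lem:weak} gives
\begin{equation}\label{eq:e3}
|g|_*=o(1).
\end{equation}

\subsection{The elastic terms}
By Lemma~\ref{lem:Y}(ii) and \eqref{eq:prof}, $Y$ is $C\Gamma$-bi-Lipschitz for large $\lambda$. It is essential that this bound does not depend on $\mu$. The maps $X(t)$ are uniformly bi-Lipschitz on $J$, since $u$ is smooth. Using $\nabla\tilde X=\nabla Y(X)\nabla X$ and Lemma~\ref{lem:Y}(i), we get
\[
|\tilde X-X|_\infty=o(1),\qquad |\nabla\tilde X-\nabla X|_1\le C\Gamma\mu .
\]
Lemma~\ref{lem:conf}(b) now controls $\dd(\tilde X,X)$. As $X(J)$ is compact, Lemma~\ref{lem:conf}(a) then controls $R_{el}$. For every fixed $\Gamma$ we obtain
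\begin{equation}\label{eq:e4}
\lim_{\mu\to0}\ \limsup_{\lambda\to\infty}\ \sup_{t\in J}\Big(\dd(\tilde X,X)+|R_{el}|_1\Big)=0 .
\end{equation}

\subsection{The energy increment}
We have $|z|^2=\omega^2a^2(\Xi'')^2+\tr R_{quadr}$. By \eqref{eq:avg}, \eqref{eq:prof} and \eqref{eq:e2},
\begin{equation}\label{eq:e5}
\Big|\,|z|_2^2-\int a^2\Big|\le C\Gamma\mu^{1/2}+o(1).
\end{equation}
Moreover,
\begin{equation}\label{eq:e6}
\big|\tilde\cE-\cE-\tfrac12|z|_2^2\big|\le|u|_\infty|z|_1+\dd(\tilde X,X).
\end{equation}

\subsection{Choice of parameters}
Take first $\Gamma$ large, then $\mu$ small, and then $\lambda$ large. Then \eqref{eq:st-N} follows from \eqref{eq:split}--\eqref{eq:e4}. Inequality \eqref{eq:st-E} follows from \eqref{eq:e1} and \eqref{eq:e4}--\eqref{eq:e6}. Finally, \eqref{eq:st-u} follows from \eqref{eq:e5}, and \eqref{eq:st-X} from \eqref{eq:e4}. This proves Proposition~\ref{prop:step}. \qed

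\section{Proof of the main Proposition~\ref{prop:main}}\label{sec:pfmain}
Put
\[
\delta=\min\Big\{\frac\eta2,\ \frac\gamma{16d},\ \frac{\gamma-Mr}{8M}\Big\}.
\]
This is a positive continuous function on $I$.

\subsection{Decomposition of the stress}
Let $R$ be given by Lemma~\ref{lem:stress} with tolerance $\delta$. Choose a smooth function $\delta_1(t)$ with $0<\delta_1\le\delta$. Since $M=4d$,
\[
\int2\sqrt{\delta_1^2+|R|^2}\le2r+4\delta\le\frac{3\gamma}{4d}.
\]
So there is a smooth $\rho_0(t)>0$ such that $\rho=2\sqrt{\delta_1^2+|R|^2}+\rho_0$ satisfies
\begin{equation}\label{eq:rho}
\Big|\,d\int\rho-\gamma\Big|\le\delta .
\end{equation}
This way of combining the stress with the energy gap is taken from \cite{BMS}.

Take a locally finite family $\chi_i\in C_c^\infty(I)$ with $\sum_i\chi_i^2=1$, such that each time lies in at most two of the supports. Define
\[
a_{ik}=\chi\,\chi_i\,\rho^{1/2}c_k(\Id+R/\rho),\qquad k\in K .
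\]
These functions are smooth and compactly supported. By Lemma~\ref{lem:nash}, and since $R$ is traceless,
\begin{equation}\label{eq:sum}
\sum_{i,k}a_{ik}^2\,k\otimes k=\chi^2(\rho\,\Id+R),\qquad \sum_{i,k}\int a_{ik}^2=\chi^2d\int\rho .
\end{equation}

\subsection{Adding the waves}
Enumerate the pairs $(i,k)$ by $l=1,2,\dots$. Apply Proposition~\ref{prop:step} to them in turn, each time to the motion produced by the previous step, with tolerance $2^{-l}\min_{\supp\chi_i}\delta$. A compact subset of $I$ is affected by finitely many steps. So the result is a regular motion $\tilde X$, equal to $X$ outside $\supp\chi$.

At any time $t$, the tolerances of the steps that affect $t$ add up to at most $\delta(t)$. This gives \eqref{eq:main-X}. By \eqref{eq:st-E}, \eqref{eq:rho} and \eqref{eq:sum},
\begin{equation}\label{eq:gap}
\big|\tilde\gamma-(1-\tfrac12\chi^2)\gamma\big|\le2\delta,
\end{equation}
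which gives \eqref{eq:main-g}. At most $2|K|$ steps affect a given time. By \eqref{eq:st-u} and the Cauchy--Schwarz inequality,
\[
|\tilde u-u|_2^2\le2|K|(\gamma+2\delta)\le4|K|\gamma .
\]
So \eqref{eq:main-u} holds with $M_1=2|K|^{1/2}$.

It remains to check that $\tilde X$ is a subsolution. We have
\[
N+\chi^2\divv(\rho\,\Id+R)=(1-\chi^2)N+\chi^2(N+\divv R)+\nabla(\chi^2\rho).
\]
Hence \eqref{eq:st-N} and \eqref{eq:sum} give $\tilde r\le(1-\chi^2)r+2\delta$. Together with \eqref{eq:gap},
\[
\begin{aligned}
\tilde\gamma-M\tilde r&\ge(1-\chi^2)(\gamma-Mr)+\tfrac12\chi^2\gamma-(2M+2)\delta\\
&\ge\tfrac12(\gamma-Mr)-(2M+2)\delta>0 .
\end{aligned}
\]
This proves Proposition~\ref{prop:main}. \qed

\section{From subsolutions to solutions}\label{sec:iter}

\begin{prop}\label{prop:h}
Let $X$ be a subsolution for $e$ on $I$, and let $\eta\in C(I;(0,\infty))$. There is a weak solution $\bar X$ on $I$ such that, at every time,
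\[
\bar\cE=e,\qquad \dd(\bar X,X)\le\eta,\qquad |\bar u-u|_2\le8M_1\gamma^{1/2}.
\]
\end{prop}

\begin{proof}
Start from $X^0=X$. Obtain $X^{l+1}$ from $X^l$ by Proposition~\ref{prop:main}, with $\chi\equiv1$ and tolerance $\min\{2^{-l-1}\eta,\gamma^l/4\}$. Then
\[
Mr^l<\gamma^l\le(3/4)^l\gamma,\qquad |u^{l+1}-u^l|_2\le M_1(3/4)^{l/2}\gamma^{1/2}.
\]
So $X^l\to\bar X$ in $\dd$ and $u^l\to\bar u$ in $L^2$, locally uniformly on $I$, and the stated bounds hold. By Lemma~\ref{lem:conf}(a), $\pat X^l=u^l\circ X^l\to\bar u\circ\bar X$ in $L^2$. Hence $\bar X$ is a motion with velocity $\bar u$.

By the same lemma, $F^l\to\bar F$ in $L^2$, $T^l\to\bar T$ in $L^1$, and $\cE^l\to\bar\cE$, all locally uniformly. Thus $\bar\cE=e$. The last two lines of \eqref{eq:el} pass to the limit from Remark~\ref{rem:kin}. The momentum equation holds because $r^l\to0$ locally uniformly.
\end{proof}

In particular, every regular motion, whatever force it needs, can be approximated in $\dd$ by solutions without force: take $e=\cE+Mr+1$.

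\begin{cor}\label{cor:ivp}
Let $X$ be a motion on $[0,t_*)$, $t_*\le\infty$, which is a subsolution for $e$ on $(0,t_*)$. Assume $e\in C([0,t_*))$ and $e(0)=\cE(0)$.
\begin{enumerate}[(i)]
\item There are infinitely many weak solutions on $[0,t_*)$ with energy $e$ and initial values $X(0)$, $u(0)$.
\item If $e$ is constant and $\liminf_{t\to t_*}(\gamma-Mr)>0$, there is also a continuum of weak solutions with these initial values and strictly decreasing energy.
\end{enumerate}
\end{cor}

\begin{proof}
(i) Apply Proposition~\ref{prop:h} with $\eta(t)\to0$ as $t\to0$. Since also $\gamma(t)\to0$, the solution $\bar X$ extends to a motion on $[0,t_*)$ with the required initial values.

Fix a non-degenerate compact interval $J\subset(0,t_*)$. The motions $\bar X$ and $X$ have different energies on $J$, so $\max_J\dd(\bar X,X)>0$. Repeat the construction with $\eta$ smaller than this number, and continue in the same way. This gives infinitely many different solutions.

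(ii) The function $\kappa(t)=\min\{1,\inf_{[t,t_*)}(\gamma-Mr)\}$ is positive and non-decreasing for $t>0$. Hence, for each $\theta\in(0,1]$, $X$ is a subsolution for the strictly decreasing profile $e-\theta\int_0^t\kappa(s)\exp(-s)\,ds$. Apply (i) to these profiles.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}
What is missing is a first subsolution.

\begin{prop}\label{prop:start}
For every $\sigma>0$ there is a motion on $[0,\infty)$, regular on $(0,\infty)$, with $X(0)=\id$, $u(0)=u_0$ and
\[
\cE\le E_0+3\sigma,\qquad r\le3\sigma,\qquad \lim_{t\to0}r(t)=0 .
\]
\end{prop}

Theorem~\ref{thm:A} follows at once. Take $\sigma=\epsilon/(3M+3)$ and $\beta=(\cE-E_0)^++Mr$. The motion is a subsolution for every $e>E_0+\beta$, so Corollary~\ref{cor:ivp}(i) applies. The rest of this section proves Proposition~\ref{prop:start}.

\subsection{Two tools}
Let $\cV(b)$ be the set of $v\in C([0,b];H)$ with $\int_0^b\Psi(v)\,dt<\infty$. The next lemma is proved in the appendix.

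\begin{lem}\label{lem:flow}
The flow $X$ of a field $v\in\cV(b)$ is a motion on $[0,b]$ with $X(0)=\id$ and velocity $v$. Each $X(t)$ is bi-Lipschitz. The function $\int W(F)$ is absolutely continuous in time, with
\begin{equation}\label{eq:power}
\frac d{dt}\int W(F)=\int\Sigma(F):Dv .
\end{equation}
If $v_l\to v$ in $C([0,b];L^2)\cap L^1(0,b;H^1)$ and $\int_0^b\Psi(v_l)\,dt$ is bounded, then the flows converge in $\dd$, uniformly on $[0,b]$.
\end{lem}

The functional $\Psi$ is convex, lower semicontinuous and densely defined on $H$. We use the following consequence of \cite[Theorem 3.2]{Bre}. For $f,v_0\in H$ and $\sigma>0$ there is $v\in C([0,\infty);H)$, locally Lipschitz on $(0,\infty)$, with $v(0)=v_0$ and
\begin{equation}\label{eq:gf}
f-\pat v\in\sigma\,\partial\Psi(v)\qquad\text{for a.e. }t .
\end{equation}
Since $\Psi$ is a seminorm on its domain, each $\zeta\in\partial\Psi(v)$ satisfies $|\zeta|_*\le1$ and $\langle\zeta,v\rangle=\Psi(v)$. Therefore, for a.e.\ $t$,
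\begin{equation}\label{eq:gf2}
|\pat v-f|_*\le\sigma,\qquad \frac d{dt}\,\frac12|v|_2^2=\langle f,v\rangle-\sigma\Psi(v).
\end{equation}
In particular, $\Psi(v)$ is integrable on bounded intervals.

Call $v\in\cV(b)$ \emph{good} if it has the following three properties:
\begin{itemize}
\item $v(0)=u_0$;
\item the flow of $v$ satisfies $\max_{[0,b]}\cE<E_0+3\sigma$;
\item there is $\varrho\in C([0,b])$ with $\varrho(0)=0$ and $\max\varrho<3\sigma$ such that
\begin{equation}\label{eq:good}
\Big|\langle v(t)-v(s),\varphi\rangle-\int_s^t\!\!\int T:D\varphi\Big|\le\Psi(\varphi)\int_s^t\varrho
\end{equation}
for all $s<t$ and all smooth solenoidal $\varphi$.
\end{itemize}
Inequality \eqref{eq:good} implies that $\int v$ is constant. Where $v$ is smooth, it means $r\le\varrho$.

\subsection{The initial layer}
We show that a good field exists on some interval $[0,t_1]$.

Let $w$ solve \eqref{eq:gf} with $f=0$, $\sigma=1$ and $w(0)=u_0$. As $\Psi(w)$ is integrable, there is a continuous function $p$ on $[0,1]$, with $p(0)=0$ and $p>0$ elsewhere, such that
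\[
\int_0^1\frac{1+\Psi(w(s))}{p(s)}\,ds<\infty .
\]
For small $t$ define $\tau(t)$ by $t=\int_0^{\tau(t)}ds/p(s)$, so that $\tau'=p(\tau)$. Then $v_1(t)=w(\tau(t))$ satisfies
\[
\int\Psi(v_1)\,dt<\infty,\qquad |\pat v_1|_*\le p(\tau(t)).
\]

Let $T_0=u_0\otimes u_0-\Sigma(F_0)\in L^1$, and let $T_0^s=\exp(s^{1/(d+3)}\Delta)T_0$ be its regularisation by the heat semigroup. Summing the Fourier series gives, for $s\le1$,
\[
|\mathbb P\divv T_0^s|_{C^1}\le Cs^{-\frac{d+2}{2(d+3)}}|T_0|_1\le Cs^{-1/2}|T_0|_1 .
\]
So $v_2(t)=-\int_0^t\mathbb P\divv T_0^s\,ds$ is continuous with values in $C^1$.

The sum $v=v_1+v_2$ lies in $\cV(t_1)$ for small $t_1$. It satisfies \eqref{eq:good} with
\[
\varrho(t)=p(\tau(t))+|T(t)-T_0^t|_1 .
\]
By Lemmas~\ref{lem:flow} and~\ref{lem:conf}, $T$ and $\cE$ are continuous. Hence $\varrho(t)\to0$ and $\cE(t)\to E_0$ as $t\to0$. So $v$ is good on $[0,t_1]$ if $t_1$ is small.

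\subsection{Continuation}\label{ssec:cont}
We show that a good field on $[0,t_1]$ extends to a good field on $[0,b]$, for any $b>t_1$.

Suppose $v$ has been defined up to a time $t_l<b$. Choose a smooth symmetric field $S_l$ with $|T(t_l)-S_l|_1\le\sigma/4$. Continue $v$ by \eqref{eq:gf} with $f=-\mathbb P\divv S_l$. Stop at the first time $t_{l+1}$ at which $|T-S_l|_1=\sigma/2$, or at $b$ if there is no such time before $b$.

On $(t_l,t_{l+1})$, \eqref{eq:gf2} gives
\begin{equation}\label{eq:c1}
|\pat v+\divv T|_*\le\tfrac32\sigma .
\end{equation}
Combine \eqref{eq:gf2} with \eqref{eq:power} and with $\int v\otimes v:Dv=0$. This gives
\begin{equation}\label{eq:c2}
\frac{d\cE}{dt}=\int(S_l-T):Dv-\sigma\Psi(v)\le-\frac\sigma2\Psi(v).
\end{equation}
So the extension is good, provided $b$ is reached after finitely many steps.

Suppose instead that $t_l\uparrow t_\infty\le b$. By \eqref{eq:c2} and $W\ge0$, the function $\Psi(v)$ is integrable up to $t_\infty$ and $\cE$ is bounded. By \eqref{eq:W} and \eqref{eq:c1}, $|\pat v|_*\le C$ on $(t_1,t_\infty)$. Mollification shows that $\langle g,\varphi\rangle\le|g|_*\Psi(\varphi)$ for all $g,\varphi\in H$ for which both factors are finite. Hence, for $t_1<s<t<t_\infty$,
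\[
\tfrac12|v(t)-v(s)|_2^2=\int_s^t\langle\pat v(t'),v(t')-v(s)\rangle\,dt'
\le C\int_s^{t_\infty}\Psi(v)\,dt'+C(t_\infty-s)\Psi(v(s)).
\]
Since $\Psi(v)$ is integrable, the right-hand side tends to zero along some sequence $s\uparrow t_\infty$. Thus $v(t)$ converges in $H$ as $t\uparrow t_\infty$, and $v\in\cV(t_\infty)$. By Lemmas~\ref{lem:flow} and~\ref{lem:conf}, $T$ is continuous in $L^1$ at $t_\infty$. This contradicts $|T(t_{l+1})-T(t_l)|_1\ge\sigma/4$.

\subsection{Smoothing}\label{ssec:smooth}
Let $v$ be good on $[0,b+1]$ and smooth on $(0,b')$, where $0\le b'\le b$. We construct a good field $\bar v$ on $[0,b]$ which is smooth on $(0,b]$ and equals $v$ for $t\le b'-1$.

Take a locally finite smooth partition of unity $(\chi_i)_{i\ge1}$ on $(0,b+1)$, with compact supports of diameter less than one. Write $\psi=\Psi(v)$. Let $v^i,T^i,\varrho^i,\psi^i$ be the space-time mollifications of $v,T,\varrho,\psi$ at a scale depending on $i$. If $\supp\chi_i\subset(0,b')$, we do not mollify at all. Given $\delta>0$, choose the scales so small that on $\supp\chi_i$
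\[
(1+|\chi_i'|)\,|v^i-v|_2+|T^i-T|_1+|\varrho^i-\varrho|\le2^{-i}\delta,
\]
and such that
\[
\int_{\supp\chi_i}\big(|\nabla(v^i-v)|_2+|\psi^i-\psi|\big)\,dt\le2^{-i}\delta .
\]

Set $\bar v=\sum_i\chi_iv^i$ and $\bar v(0)=u_0$. Only large $i$ contribute near $t=0$, so $\bar v$ is continuous in $H$ there. Since $\Psi(v^i)\le\psi^i$, we have $\int_0^b\Psi(\bar v)\le\int_0^b\psi+\delta$. Also $\bar v\to v$ in $C_tL^2\cap L^1_tH^1$ as $\delta\to0$. By Lemmas~\ref{lem:flow} and~\ref{lem:conf}, $\bar T\to T$ in $L^1$ and $\bar\cE\to\cE$, uniformly on $[0,b]$.

Using $\sum_i\chi_i'=0$, write
\[
\begin{aligned}
\pat\bar v+\divv\bar T={}&\sum_i\chi_i(\pat v^i+\divv T^i)+\sum_i\chi_i\divv(T-T^i)\\
&+\divv(\bar T-T)+\sum_i\chi_i'(v^i-v).
\end{aligned}
\]
Mollifying a test field does not increase $\Psi$, so \eqref{eq:good} gives $|\pat v^i+\divv T^i|_*\le\varrho^i$. The fields $v^i-v$ have mean zero. Therefore
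\[
\bar r(t)\le\varrho(t)+|\bar T(t)-T(t)|_1+C\delta\sum_{i:\ t\in\supp\chi_i}2^{-i}.
\]
The right-hand side tends to zero as $t\to0$. For small $\delta$ its supremum is less than $3\sigma$. So $\bar v$ is good, with $\bar r$ in the role of $\varrho$.

\subsection{Conclusion}
The three preceding steps give a good field on $[0,1]$ that is smooth on $(0,1]$. Suppose we have a good field on $[0,l]$ that is smooth on $(0,l]$. Extend it to $[0,l+2]$ by Section~\ref{ssec:cont}, and apply Section~\ref{ssec:smooth} with $b'=l$ and $b=l+1$. The result is good on $[0,l+1]$, smooth on $(0,l+1]$, and unchanged on $[0,l-1]$. These fields stabilise on bounded intervals. The flow of their limit is the motion claimed in Proposition~\ref{prop:start}. \qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}
We close the energy gap at a single instant and keep it open afterwards. This is the way wild data are produced for the Euler equations in \cite{DLS,SW}.

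Let $X^0$ be the motion of Proposition~\ref{prop:start}, and take the constant profile $e=E_0+(3M+4)\sigma$. Then $\gamma^0-Mr^0\ge\sigma$ on $(0,\infty)$. Choose $t_0>0$ so small that
\[
\dd(X^0(t_0),\id)+|u^0(t_0)-u_0|_2\le\sigma,\qquad \gamma^0(t_0)\le(3M+5)\sigma .
\]
Obtain $X^{l+1}$ from $X^l$ by Proposition~\ref{prop:main}, with tolerance $\min\{2^{-l-1}\sigma,\gamma^l/4\}$ and a cutoff $\chi$ such that
\[
\chi(t_0)=1,\qquad \supp\chi\subset\big\{t>0:\ |t-t_0|<2^{-l},\ \gamma^l(t)<2\gamma^l(t_0)\big\}.
\]
Then
\[
\gamma^l(t_0)\le(3/4)^l\gamma^0(t_0),\qquad \sup_t|u^{l+1}-u^l|_2\le M_1\big(2\gamma^l(t_0)\big)^{1/2}.
\]
As in the proof of Proposition~\ref{prop:h}, the sequence converges uniformly to a motion $X$ on $(0,\infty)$. It satisfies $\cE(t_0)=e$ and
\[
\dd(X(t_0),\id)+|u(t_0)-u_0|_2\le C(d)\,(\sigma+\sigma^{1/2}).
\]
The right-hand side is less than $\epsilon$ if $\sigma$ is small.

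For $t\ge t_0+2^{-l}$ we have $X=X^l$. Hence $X$ is a subsolution for $e$ on $(t_0,\infty)$, and $\gamma-Mr\ge\sigma$ for $t>t_0+1$. Shift $t_0$ to the origin and apply Corollary~\ref{cor:ivp}, with $X_*=X(t_0)$ and $u_*=u(t_0)$. \qed

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}
As in \cite{Sz}, we open the sheet into a layer whose width grows linearly. The additional point here is to keep the strain bounded.

Fix a smooth non-decreasing function $\phi$ with $\phi=0$ on $[0,\frac12]$ and $\phi=1$ on $[1,\infty)$. Let $\kappa\in(0,1)$, $c=\kappa U$ and $t_*=1/(4c)$. With $y=\dist(x_2,\frac12\ZZ)$, put
\[
u(t,x)=\phi\Big(\frac y{ct}\Big)u_0(x),\qquad X(t,x)=x+\int_0^tu(s,x)\,ds,\qquad 0<t<t_* .
\]
The field $u$ is smooth, has mean zero, is parallel to $\mathbf e_1$, and depends only on $(t,x_2)$. So $X$ is its flow, and $\divv(u\otimes u)=0$.

We have $\nabla X=\Id$ outside the layer $\{y\le ct\}$, which has measure $4ct$. Inside the layer,
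\[
|\partial_2X_1|\le\frac Uc\int_{1/2}^1\frac{\phi'(s)}s\,ds\le\frac2\kappa .
\]
By Lemma~\ref{lem:conf}(b), $X$ is a motion on $[0,t_*)$ with $X(0)=\id$ and $u(0)=u_0$, and it is regular on $(0,t_*)$. There is also a constant $C_\kappa$, independent of $U$, with
\[
|W(F)-W(F_0)|_1+|\Sigma(F)-\Sigma(F_0)|_1\le C_\kappa\,ct .
\]

The kinetic energy equals $\frac12U^2-c_0U^2ct$, where $c_0=2\int_0^1(1-\phi^2)\ge1$. Let $\Omega(s)=\int_s^\infty s'\phi'(s')\,ds'$, so that $0\le\Omega\le1$ and $\Omega=0$ on $[1,\infty)$. Then
\[
\pat u=\divv\Big(\pm cU\,\Omega\Big(\frac y{ct}\Big)(\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1)\Big),
\]
with the plus sign near $x_2=0$ and the minus sign near $x_2=\frac12$. Hence $|\pat u|_*\le6\kappa U^2ct$.

Take the constant profile $e=E_0$. Since $\Sigma(F_0)$ is constant,
\[
\gamma-Mr\ge\big((1-6M\kappa)U^2-(M+1)C_\kappa\big)\,ct .
\]
Choose $\kappa=1/(12M)$. If $U^2>2(M+1)C_\kappa$, the right-hand side is a positive multiple of $t$. Corollary~\ref{cor:ivp} now gives the theorem. \qed

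\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:conf}}
(a) Along a Cauchy sequence, the maps and their inverses converge uniformly, so the limit is a measure-preserving homeomorphism. The gradients converge in every $L^q$, and a.e.\ along a subsequence. This identifies the determinant and the $L^1$ limit of $W(\nabla XF_0)$. So the space is complete.

Composition with a measure-preserving map is an isometry of $L^q$. Approximating $f$ by continuous functions gives the continuity of $(X,f)\mapsto f\circ X^{\pm1}$.

If $X_l\to X$ in $\dd$, then $G_l=\nabla X_lF_0$ converges in measure and $W(G_l)$ is equi-integrable. By \eqref{eq:W}, so are $|G_l|^2$ and $\Sigma(G_l)$. By Vitali's theorem $G_l$ converges in $L^2$ and $\Sigma(G_l)$ converges in $L^1$. Composing with $X_l^{-1}$ finishes the proof of (a).

(b) Let $\det A=1$, and let $A$ and $A^{-1}$ have operator norm at most $\Lambda$. Write $A=Q\exp S$ with $Q\in SO(d)$, $S$ symmetric and $|S|\le C_\Lambda$. For any $G\in\RR^{d\times m}$, \eqref{eq:W} gives
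\[
\frac d{ds}W\big(\exp(sS)G\big)=\Sigma\big(\exp(sS)G\big):S\le C_W|S|\big(1+W(\exp(sS)G)\big).
\]
Gronwall's inequality and frame indifference give $W(AG)\le C_\Lambda(1+W(G))$. This is the pointwise bound.

Now let $X_l,X_l'$ be $\Lambda$-bi-Lipschitz with $|X_l-X_l'|_\infty+|\nabla X_l-\nabla X_l'|_1\to0$. We have $|X_l^{-1}-X_l'^{-1}|_\infty\le\Lambda|X_l-X_l'|_\infty$. The gradients are bounded, so their difference tends to zero in every $L^q$, and a.e.\ along a subsequence. Since $W$ is uniformly continuous on bounded sets, dominated convergence handles the last term of $\dd$. Hence $\dd(X_l,X_l')\to0$, which proves the existence of $\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:stress}}
The field $\pat u$ is solenoidal and has mean zero. So $N=\divv R_0$, where
\[
R_0=2D\Delta^{-1}\pat u+T\in C(I;L^1).
\]
In particular $r$ is continuous.

Let $\mathcal K$ be the closed subspace of symmetric $A\in L^1$ with $|\divv A|_*=0$. We claim that $|\divv A|_*=\dist_{L^1}(A,\mathcal K)$ for all symmetric $A\in L^1$. The inequality $\le$ is clear. For the other one, the Hahn--Banach theorem gives a symmetric $B$ with $|B|_\infty\le1$ which annihilates $\mathcal K$ and satisfies $\int A:B=\dist(A,\mathcal K)$. The space $\mathcal K\cap L^2$ is the orthogonal complement of $\{D\varphi:\varphi\in H\cap H^1\}$, and the latter is closed in $L^2$. So $B=D\varphi$ with $\varphi\in H$ and $\Psi(\varphi)\le1$. Testing with mollifications of $\varphi$ proves the claim.

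Consequently, for each $s\in I$ there is a smooth symmetric $R_s(x)$ with
\[
|R_s|_1<r(t)+\eta(t),\qquad |N(t)+\divv R_s|_*<\eta(t)
\]
at $t=s$, and hence for all $t$ near $s$. Both conditions are convex in $R_s$, so a partition of unity in time gives a smooth $R$. Passing to the traceless part does not increase $|R|$, and it changes $\divv R$ by a gradient. \qed

\subsection{Proof of Lemma~\ref{lem:flow}}
By Korn's inequality in $L^{2d}$ and interpolation, there is $\theta\in(0,1)$ with
\begin{equation}\label{eq:interp}
|f|_\infty\le C|f|_2^\theta\big(|f|_2+\Psi(f)\big)^{1-\theta}.
\end{equation}
So $v\in L^1(0,b;C^0)$. Integrating along segments, after mollification, gives
\[
|(v(x)-v(y))\cdot(x-y)|\le\Psi(v)\,|x-y|^2 .
\]
Hence the equation $\pat X=v(t,X)$ is uniquely solvable forwards and backwards in time, and $X(t)$ is bi-Lipschitz with constant $\exp\int\Psi(v)$.

Let $v_l\to v$ as in the statement, with flows $X_l$. By \eqref{eq:interp}, $v_l\to v$ in $L^1(0,b;C^0)$. Since
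\[
\pat|X_l-X|\le\Psi(v)|X_l-X|+|v_l-v|_\infty,
\]
we get $X_l\to X$ uniformly. Taking for $v_l$ the spatial mollifications of $v$ shows that $X(t)$ preserves measure.

It follows that $\nabla v\circ X\in L^1((0,b)\times\Td)$. For a.e.\ $x$, let $G(\cdot,x)$ solve
\[
\pat G=\nabla v(t,X)\,G,\qquad G(0)=\Id .
\]
Then $\det G=1$. Also $\pat|G|^2\le2\Psi(v)|G|^2$, so $G$ is bounded. Define $G_l$ in the same way from $v_l$. The maps $X_l$ preserve measure and converge uniformly, so $\nabla v_l\circ X_l\to\nabla v\circ X$ in $L^1((0,b)\times\Td)$. Along a subsequence, the convergence holds in $L^1(0,b)$ for a.e.\ $x$. For these $x$ we have $G_l\to G$ uniformly in $t$. By dominated convergence, $\sup_t|G_l-G|_1\to0$, and this holds for the whole sequence.

For the spatial mollifications, $G_l=\nabla X_l$. Hence $G=\nabla X$, and the same identity holds for every field in $\cV(b)$. Lemma~\ref{lem:conf}(b) now shows that $X$ is $\dd$-continuous and that $X_l\to X$ uniformly in $\dd$. By Lemma~\ref{lem:conf}(a), $\pat X=v\circ X$ is continuous in $L^2$. So $X$ is a motion.

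Finally, for a.e.\ $x$,
\[
\pat W(GF_0)=\Sigma(GF_0):Dv(t,X).
\]
The right-hand side is bounded by $C(1+W(F_0))\Psi(v)$. Integrating in $x$ gives \eqref{eq:power}. \qed

\begin{thebibliography}{99}

\bibitem{Ball} J.~M. Ball. Some open problems in elasticity. In \emph{Geometry, Mechanics, and Dynamics}, 3--59. Springer, 2002.

\bibitem{BSS} C.~Bardos, C.~Sulem, and P.-L. Sulem. Longtime dynamics of a conductive fluid in the presence of a strong magnetic field. \emph{Trans. Amer. Math. Soc.}, 305:175--191, 1988.

\bibitem{BBV} R.~Beekie, T.~Buckmaster, and V.~Vicol. Weak solutions of ideal MHD which do not conserve magnetic helicity. \emph{Ann. PDE}, 6, 2020.

\bibitem{Bre} H.~Brezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem{BLN} A.~C. Bronzi, M.~C. Lopes Filho, and H.~J. Nussenzveig Lopes. Wild solutions for 2D incompressible ideal flow with passive tracer. \emph{Commun. Math. Sci.}, 13:1333--1343, 2015.

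\bibitem{BCV} T.~Buckmaster, M.~Colombo, and V.~Vicol. Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1. \emph{J. Eur. Math. Soc.}, 24:3333--3378, 2022.

\bibitem{BV} T.~Buckmaster and V.~Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.}, 189:101--144, 2019.

\bibitem{BMS} J.~Burczak, S.~Modena, and L.~Sz\'ekelyhidi. Non uniqueness of power-law flows. \emph{Comm. Math. Phys.}, 388:199--243, 2021. arXiv:2007.08011.

\bibitem{Daf} C.~M. Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}. Springer, 4th edition, 2016.

\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi. Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 224:471--514, 2017.

\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

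\bibitem{DST} S.~Demoulini, D.~M.~A. Stuart, and A.~E. Tzavaras. A variational approximation scheme for three-dimensional elastodynamics with polyconvex energy. \emph{Arch. Ration. Mech. Anal.}, 157:325--344, 2001.

\bibitem{DiP} R.~J. DiPerna. Convergence of approximate solutions to conservation laws. \emph{Arch. Ration. Mech. Anal.}, 82:27--70, 1983.

\bibitem{Ebin} D.~G. Ebin. Global solutions of the equations of elastodynamics of incompressible neo-Hookean materials. \emph{Proc. Natl. Acad. Sci. USA}, 90:3802--3805, 1993.

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas. H\"older continuous dissipative solutions of ideal MHD with nonzero helicity. Preprint, 2025.

\bibitem{FLS} D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi. Bounded solutions of ideal MHD with compact support in space-time. \emph{Arch. Ration. Mech. Anal.}, 239:51--93, 2021.

\bibitem{Adm} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}. Preprint, arXiv:2612.15427, 2026.

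\bibitem{Lei} Z.~Lei. Global well-posedness of incompressible elastodynamics in two dimensions. \emph{Comm. Pure Appl. Math.}, 69:2072--2106, 2016.

\bibitem{MQ} S.~Mao and P.~Qu. Non-uniqueness for the nonlinear dynamical Lam\'e system. Preprint, 2025.

\bibitem{MS} S.~Modena and L.~Sz\'ekelyhidi. Non-uniqueness for the transport equation with Sobolev vector fields. \emph{Ann. PDE}, 4:18, 2018.

\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.}, 60:383--396, 1954.

\bibitem{ST} T.~C. Sideris and B.~Thomases. Global existence for three-dimensional incompressible isotropic elastodynamics. \emph{Comm. Pure Appl. Math.}, 60:1707--1730, 2007.

\bibitem{Sz} L.~Sz\'ekelyhidi. Weak solutions to the incompressible Euler equations with vortex sheet initial data. \emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

\bibitem{SW} L.~Sz\'ekelyhidi and E.~Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.}, 206:333--366, 2012.

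\bibitem{Wie} E.~Wiedemann. Existence of weak solutions for the incompressible Euler equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:727--730, 2011.

\end{thebibliography}

\end{document}
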